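\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\cent}{\mathfrak{C}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\zero}{\operatorname{Zero}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\supp}{\operatorname{supp}}

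\begin{document}

\title[On the centralizer of generic vector fields]{On the centralizer of generic vector fields: triviality in every regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a closed connected manifold, for every $1\le r\le\infty$, the only $C^r$ vector fields that commute with a $C^r$-generic vector field are its constant multiples. This answers Smale's question on generic centralizers in the setting of vector fields. The best previous general result, due to Leguil, Obata and Santiago, gives quasi-triviality for $r=1$.

Along the way we prove Thom's conjecture for $C^1$ first integrals: for every $1\le r\le\infty$, all $C^1$ first integrals of a $C^r$-generic vector field are constant. No closing lemma is used.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The centralizer of a dynamical system collects the systems that commute with it. One expects a typical system to have no symmetries apart from the obvious ones. In this paper we confirm this for vector fields. Throughout, $M$ is a closed connected smooth manifold of dimension $d$, and a property is \emph{generic} if it holds on a residual set.

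\subsection*{Centralizers of diffeomorphisms}

Smale \cite{Smale} asked whether a typical $C^r$ diffeomorphism commutes only with its own powers. The answer is positive on the circle by Kopell \cite{Kopell}, and for large classes of smooth hyperbolic systems by Palis and Yoccoz \cite{PY}. Bonatti, Crovisier and Wilkinson \cite{BCW} proved it for $C^1$-generic diffeomorphisms of any closed manifold. For $r>1$ the general problem is, to our knowledge, open.

\subsection*{Centralizers of flows}

Let $\X^r(M)$ be the space of $C^r$ vector fields with the $C^r$ topology. For $X\in\X^r(M)$ and $1\le s\le r$, put
\[
\cent^s(X):=\{Y\in\X^s(M):[X,Y]=0\}.
\]
Following Leguil, Obata and Santiago \cite{LOS}, we call this centralizer \emph{collinear} if $X\wedge Y\equiv0$ for each of its elements $Y$. It is \emph{quasi-trivial} if each element is $fX$ for a first integral $f$, and \emph{trivial} if it equals $\R X$. Smale's problem takes the following form, see \cite[Question 2]{LOS}.

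\begin{question}\label{q.smale}
Does a $C^r$-generic vector field have trivial centralizer?
\end{question}

Most of the known results assume hyperbolicity or expansiveness. Kato and Morimoto \cite{KM} treated Anosov flows, and Sad \cite{Sad} obtained an open and dense set of $C^\infty$ Axiom A flows with strong transversality. Various expansive flows are studied in \cite{Oka,BRV,BFH,HW}. Bonomo and Varandas \cite{BV} settled the $C^1$-generic volume preserving case.

Without such assumptions, the main result is \cite[Theorem B]{LOS}: a $C^1$-generic vector field has quasi-trivial $C^1$-centralizer. Triviality is obtained there when there are at most countably many chain recurrence classes. Obata \cite{Obata} proved related $C^1$-generic results for diffeomorphisms commuting with a flow. These proofs rely on perturbation lemmas that are specific to the $C^1$ topology.

\subsection*{Trivial centralizers}

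Our main result answers Question \ref{q.smale} for all $r$.

\begin{maintheorem}\label{t.A}
For every $1\le r\le\infty$ there is a residual set $\mathcal R\subset\X^r(M)$ such that $\cent^r(X)=\R X$ for every $X\in\mathcal R$.
\end{maintheorem}

It is the combination of two independent statements. The first one excludes symmetries transverse to the flow.

\begin{maintheorem}\label{t.B}
For every $1\le r\le\infty$, a $C^r$-generic vector field has collinear $C^r$-centralizer.
\end{maintheorem}

For finite $r$ the obstruction turns out to be local, and the proof takes one page. In particular this gives a short proof of the generic collinearity theorem of \cite{LOS}. For $r=\infty$ there is no local obstruction, since a smooth vector field has smooth flow boxes. This case occupies the last section.

\subsection*{First integrals}

Thom conjectured that a generic vector field has only constant first integrals. This is known for first integrals of class $C^d$, by work of Peixoto \cite{Peixoto}, Ma\~n\'e (see \cite[Section 4]{LOS}) and Hurley \cite{Hurley} which rests on Sard's theorem. Cresson, Daniilidis and Shiota \cite{CDS} use a nonsmooth Sard theorem to treat Lipschitz first integrals in the $C^1$ topology. An argument of this type needs some tameness of the function, because Sard's theorem fails for general $C^1$ functions \cite{Whitney}. The case of arbitrary $C^1$ first integrals is stated as open in \cite{LOS,Obata}, where it is identified as the missing step towards $C^1$-generic triviality.

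\begin{maintheorem}\label{t.C}
For every $1\le r\le\infty$, a $C^r$-generic vector field $X$ has the following property: each $Y\in\cent^1(X)$ with $X\wedge Y\equiv0$ is a constant multiple of $X$. In particular, every $f\in C^1(M)$ with $Xf=0$ is constant.
\end{maintheorem}

\begin{remark}
One cannot in general replace ``residual'' by ``open and dense'' in Theorem \ref{t.A}. For $2\le r<\infty$, Turaev \cite[Section 2]{Turaev} shows that surface diffeomorphisms with an open set of periodic points of the same period are dense in a non-empty $C^r$-open set. The corresponding three-dimensional flows have an open set of periodic orbits, which supports non-constant $C^r$ first integrals.
\end{remark}

Two stronger statements are not decided here.

\begin{question}
Let $1\le s<r$. Is $\cent^s(X)$ collinear for a $C^r$-generic $X$? Are the merely continuous first integrals of a generic vector field constant?
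\end{question}

\subsection{General notions on vector fields}

We fix a Riemannian metric and write $n:=d-1$. The flow of $X$ is $X_t$, its set of zeros is $\zero(X)$, and $M_X:=M\setminus\zero(X)$. For $C^1$ vector fields $X$ and $Z$,
\begin{equation}\label{e.lie}
\frac{d}{dt}\Big(DX_t(x)^{-1}Z(X_t(x))\Big)=DX_t(x)^{-1}[X,Z](X_t(x)).
\end{equation}
Hence $DX_t$ carries $Z$ to $Z$ along any orbit segment on which $[X,Z]=0$. It does so modulo $X$ if $[X,Z]$ is collinear to $X$. Commuting vector fields have commuting flows.

Let $\cH$ be the set of vector fields all of whose zeros are hyperbolic. It is open and dense in each $\X^r(M)$, see \cite{PdM}. If $X\in\cH$, then $\zero(X)$ is finite and every $Y\in\cent^1(X)$ vanishes on it. Moreover, there is $C>0$ such that
\begin{equation}\label{e.dom}
|V(x)|\le C\|V\|_{C^1}|X(x)|\quad\text{for every $V\in\X^1(M)$ vanishing on $\zero(X)$.}
\end{equation}
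If $Y\in\cent^1(X)$ is collinear to $X$, then $Y=fX$ on $M_X$, where $f\in C^1(M_X)$ and $Xf=0$.

When $d=1$ and $X\in\cH$, such an $f$ is constant on each arc of $M_X$. It equals $Y'(\sigma)/X'(\sigma)$ on both sides of a zero $\sigma$, so it is constant. All three theorems follow, and \emph{from now on we assume $d\ge2$}.

A point $x$ is \emph{wandering} if it has a neighborhood $U$ with $X_t(U)\cap U=\emptyset$ for all large $t$. A wandering point lies on a \emph{wandering disk}. By this we mean a smooth open $n$-disk $\Sigma$, with closure transverse to $X$, such that $(t,y)\mapsto X_t(y)$ is injective on $\R\times\Sigma$. For $\tau>0$ we call $F=X_{(0,\tau)}(\Sigma)$ a \emph{wandering box}.

\medskip
\noindent\textbf{Organization of the paper.} Section \ref{s.finite} proves Theorem \ref{t.B} for finite $r$, and Section \ref{s.integrals} proves Theorem \ref{t.C}. In Section \ref{s.generic} we deduce Theorems \ref{t.A} and \ref{t.B} from a statement on persistent symmetries, which is proved in Section \ref{s.smooth}.

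\section{Collinearity in finite regularity}\label{s.finite}

An orbit of a $C^r$ vector field is a $C^{r+1}$ curve. So if $Y\in\cent^r(X)$, the flow of $X$ sends certain $C^{r+1}$ curves to $C^{r+1}$ curves. We show that a generic $C^r$ flow is too rough to do this.

Fix $1\le r<\infty$ and embed $M$ in a Euclidean space. A curve $\gamma\colon[0,1/N]\to M$ is \emph{$N$-regular} if it is $C^r$, its derivatives of orders $1,\dots,r$ are bounded by $N$, and the last one is $N$-Lipschitz. For $x\in M$, let $\mathcal F(x,N)$ be the set of $X\in\X^r(M)$ for which there is a curve $\gamma$ such that
\begin{itemize}
\item $\gamma(0)=x$ and $|X(x)\wedge\gamma'(0)|\ge1/N$;
\item $X_t\circ\gamma$ is $N$-regular for every $t\in[0,1/N]$.
\end{itemize}

\begin{lemma}\label{l.rough}
The set $\mathcal F(x,N)$ is closed and has empty interior.
\end{lemma}

\begin{proof}
Closedness follows from the Arzel\`a--Ascoli theorem. Smooth fields $X$ with $X(x)\neq0$ are dense, so it suffices to approximate such an $X$ from outside $\mathcal F(x,N)$.

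Take smooth flow box coordinates $(t,y)$ centered at $x$, with $X=\partial_t$, defined for $|t|,|y|<2\tau$, where $\tau\le1/N$. Let $\beta\ge0$ be a non-zero smooth function supported in $(0,\tau/2)$. Let $\phi\ge0$ be smooth and supported in the unit ball of $\R^n$, with $\phi(0)=1$. Put
\[
X^\delta:=\big(1+\delta^{r+1/2}\beta(t)\phi(y/\delta)\big)X .
\]
Then $X^\delta\to X$ in $\X^r(M)$ as $\delta\to0$.

Suppose that $X^\delta\in\mathcal F(x,N)$, with curve $\gamma$. The constants $c,s_0,C>0$ below do not depend on $\delta$ or $\gamma$. For $0\le s\le s_0$, the coordinates of $\gamma(s)$ satisfy $|t|<\tau/2$ and $cs\le|y|<\tau$. Consider
\[
g(s):=X^\delta_\tau(\gamma(s))-X_\tau(\gamma(s)).
\]
As $X_\tau$ is smooth, $g$ is $C^r$ and its $r$-th derivative is $C$-Lipschitz. It vanishes on $[\delta/c,s_0]$, because the corresponding orbit segments miss the perturbation. For small $\delta$, Taylor's formula at $s=\delta/c$ gives $|g(0)|\le C\delta^{r+1}$. But the orbit of $x$ has been accelerated, so $|g(0)|\ge c\,\delta^{r+1/2}$. This is impossible for small $\delta$.
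\end{proof}

\begin{proof}[Proof of Theorem \ref{t.B} for $r<\infty$]
Fix a countable dense subset of $M$. If some $Y\in\cent^r(X)$ is not collinear to $X$, then $X(x)\wedge Y(x)\ne0$ at a point $x$ of this subset. Let $\gamma(s):=Y_s(x)$. The curves $X_t(\gamma(s))=Y_s(X_t(x))$ are orbits of $Y$, so they are uniformly bounded in $C^{r+1}$. Hence $X\in\mathcal F(x,N)$ for some integer $N$. By Lemma \ref{l.rough}, such fields $X$ form a meager set.
\end{proof}

\section{The study of first integrals}\label{s.integrals}

A first integral of a perturbation of $X$ can be a Lyapunov function for $X$. This mechanism goes back to Ma\~n\'e. Here Baire's theorem will provide such a function for \emph{every} small ball, and the next proposition shows that this cannot happen.

Let $X\in\cH\cap\X^1(M)$. A function $f\in C^1(M_X)$ is \emph{admissible} if $fX$ extends to a $C^1$ vector field on $M$ that vanishes on $\zero(X)$.

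\begin{proposition}\label{p.lyap}
Let $B\subset M_X$ be a non-empty open set and let $\mathcal D$ be a basis of its topology. Then there is a non-empty $D\in\mathcal D$ for which no admissible $f$ satisfies
\begin{equation}\label{e.lyap}
Xf<0\ \text{ on }D,\qquad Xf=0\ \text{ on }M_X\setminus D .
\end{equation}
\end{proposition}

\subsection{Contraction along wandering orbits}

The following lemma will be used again in Section \ref{s.smooth}.

\begin{lemma}\label{l.contract}
Let $X\in\cH$ and let $\Sigma$ be a wandering disk. For almost every $y\in\Sigma$, one of the following holds.
\begin{enumerate}
\item[(i)] The point $y$ is in the basin of a zero which is a sink.
\item[(ii)] There are a transverse disk $\Sigma_\infty$ and times $t_i\to+\infty$ such that the points $X_{t_i}(y)$ lie in $\Sigma_\infty$ and converge in it. The corresponding Poincar\'e maps $h_i$, defined near $y$ in $\Sigma$, satisfy $\min_{|v|=1}|Dh_i(y)v|\to0$.
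\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Sigma$ is wandering and $M$ has finite volume,
\[
\int_\Sigma\int_0^\infty|\det DX_t(y)|\,dt\,dy<\infty .
\]
The $t$-derivative of $\log|\det DX_t(y)|$ is bounded, so $\det DX_t(y)\to0$ for almost every $y$. The stable manifolds of the zeros other than sinks are invariant and have measure zero, so they meet $\Sigma$ in a null set. Take $y$ outside these two null sets.

If (i) fails, then $\omega(y)$ contains a point of $M_X$, since it is connected and $\zero(X)$ is finite. Let $\Sigma_\infty$ pass through that point, and choose the times $t_i$ accordingly. The field $X$ is uniformly transverse to both disks at the points considered. Hence $|\det Dh_i(y)|\le C|\det DX_{t_i}(y)|\to0$.
\end{proof}

Fix a wandering box $F=X_{(0,\tau)}(\Sigma)$. Let $\mathcal A$ be the vector space of admissible functions with $Xf=0$ outside $F$. For $f\in\mathcal A$ and $y\in\Sigma$, put
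\[
f^-(y):=f(y),\qquad f^+(y):=f(X_\tau(y)).
\]
Thus $f(X_t(y))$ equals $f^-(y)$ for $t\le0$ and $f^+(y)$ for $t\ge\tau$.

\begin{lemma}\label{l.flows}
On some non-empty open set $\Sigma'\subset\Sigma$ there are continuous local flows $\varphi^+$ and $\varphi^-$, with injective orbits, such that $f^\pm$ is $\varphi^\pm$-invariant for every $f\in\mathcal A$.
\end{lemma}

\begin{proof}
Let $q(y)$ be the dimension of $\{df^+(y):f\in\mathcal A\}$. We first check that $q(y)<n$ at the points given by Lemma \ref{l.contract}.

In case (i), let $\sigma$ be the sink and let $V$ extend $fX$. For $y'$ near $y$, we have $V=f^+(y')X$ along an orbit that converges to $\sigma$. Divide by the distance to $\sigma$ and pass to a limit. This shows that $f^+(y')$ is an eigenvalue of $DX(\sigma)^{-1}DV(\sigma)$. So $f^+$ is constant near $y$. (Compare the treatment of sinks in \cite[Section 3]{LOS}.)

In case (ii), take unit vectors $v_i$ with $Dh_i(y)v_i\to0$, and let $v$ be a limit point of them. For large $i$ we have $f^+=f\circ h_i$ near $y$. Therefore $df^+(y)v=0$ for every $f\in\mathcal A$.

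The function $q$ is lower semicontinuous, so $q<n$ everywhere. Near a point where it takes its maximal value $q$, there are $C^1$ coordinates $(z_1,\dots,z_n)$ whose first $q$ members have the form $f^+$. By maximality, $\partial f^+/\partial z_n=0$ for all $f\in\mathcal A$. Let $\varphi^+$ be the translation in $z_n$. Repeating the argument with $-X$ inside this chart gives $\varphi^-$.
\end{proof}

\subsection{Closed alternating paths}

Closed paths that alternate between two foliations are a classical obstruction to writing a function as a sum of two leafwise constant functions. They are the ``lightning bolts'' of \cite{MO} and the periodic cycles of \cite{KK}. We need one with a corner that is visited only once.

\begin{lemma}\label{l.loop}
There are points $y_1,\dots,y_n,y_1',\dots,y_n'\in\Sigma'$ and an index $i$ such that $y_i$ differs from the other $2n-1$ points of this list, and
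\begin{equation}\label{e.loop}
\sum_{l=1}^n(-1)^l\big((f^+-f^-)(y_l)-(f^+-f^-)(y'_l)\big)=0\quad\text{for all }f\in\mathcal A .
\end{equation}
\end{lemma}

\begin{proof}
Let $\epsilon_l$ be the sign of $(-1)^l$ and fix $y_0\in\Sigma'$. For small $\mathbf s\in\R^{n+1}$, define $y_l(\mathbf s):=\varphi^{\epsilon_l}_{s_l}(y_{l-1}(\mathbf s))$ for $1\le l\le n+1$. Choosing the $s_l$ one at a time, we find a parameter for which these points are distinct. On a neighborhood of that parameter, the maps $y_l(\cdot)$ have pairwise disjoint images.

By invariance of domain, the continuous map $y_{n+1}(\cdot)$ from this neighborhood to the $n$-manifold $\Sigma'$ is not injective. Take $\mathbf s\ne\mathbf s'$ with the same image, and write $y_l=y_l(\mathbf s)$, $y'_l=y_l(\mathbf s')$. If $i$ is the first index with $s_i\ne s_i'$, then $y_i\ne y_i'$. In particular $i\le n$, and $y_i$ differs from all the other points.

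Summing the identities $f^{\epsilon_l}(y_l)=f^{\epsilon_l}(y_{l-1})$ gives
\[
\sum_{l=1}^n(-1)^l(f^+-f^-)(y_l)=f^{\epsilon_1}(y_0)-f^{\epsilon_{n+1}}(y_{n+1}).
\]
The right-hand side is the same for $\mathbf s$ and $\mathbf s'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.lyap}]
Suppose that \eqref{e.lyap} has an admissible solution for every non-empty $D\in\mathcal D$. Such a solution is non-increasing along orbits and strictly decreasing in $D$. So the points of $D$ are wandering, and there is a wandering box $F\subset B$.

Apply Lemmas \ref{l.flows} and \ref{l.loop}. Choose $D\in\mathcal D$ with $X_{\tau/2}(y_i)\in D\subset F$, so small that it misses the orbit segments in $F$ of the other $2n-1$ points. The corresponding solution $f$ belongs to $\mathcal A$. The function $f^+-f^-$ is negative at $y_i$ and vanishes at the other points. This contradicts \eqref{e.loop}.
\end{proof}

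\subsection{Proof of Theorem \ref{t.C}}

Let $B$ be an open ball and $E$ a smooth vector field. Let $\mathcal B(B,E)$ be the set of $X\in\cH\cap\X^r(M)$ that do not vanish on $\overline B$ and admit a collinear $Y=fX\in\cent^1(X)$ with $Ef>0$ on $\overline B$. If $X\in\cH$, then $M_X$ is connected, so a non-constant $f$ has $df\ne0$ somewhere. Hence countably many sets $\mathcal B(B,E)$ cover all the $X\in\cH$ for which the theorem fails. It suffices to show that each $\mathcal B=\mathcal B(B,E)$ is meager.

The pairs $(X,Y)$ as above form a Borel subset of the Polish space $\X^r(M)\times\X^1(M)$. So $\mathcal B$ is analytic, and it has the Baire property \cite[Theorem 21.6]{Kechris}. If it is not meager, there is a non-empty open set $\cU$ such that $\cU\setminus\mathcal B$ is meager.

Let $\mathcal D$ be a countable basis of $B$. For $D\in\mathcal D$, take a smooth function $\phi_D\ge0$ which is positive exactly on $D$, and put $Z_{D,l}:=2^{-l}\phi_DE$. Translations preserve meager sets. We can therefore choose $X\in\cU\cap\mathcal B$ such that $X+Z_{D,l}\notin\cU\setminus\mathcal B$ for all $D\in\mathcal D$ and all integers $l\ge1$.

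Given $D$, for large $l$ the field $X'=X+Z_{D,l}$ lies in $\cU$, hence in $\mathcal B$. It has the same zeros as $X$ and coincides with $X$ near them. So the function $f$ associated with $X'$ is admissible for $X$. Since $X'f=0$,
\[
Xf=-2^{-l}\phi_D\,Ef ,
\]
and $f$ satisfies \eqref{e.lyap}. As $D$ is arbitrary, this contradicts Proposition \ref{p.lyap}. The last assertion of the theorem follows by taking $Y=fX$. \qed

\section{The generic case}\label{s.generic}

It remains to treat collinearity for $r=\infty$. For an integer $\kappa\ge2$, let $\cH_\kappa$ be the set of smooth $X\in\cH$ such that $|\mathrm{Re}\,\mu|<\kappa|\mathrm{Re}\,\mu'|$ whenever $\mu,\mu'$ are eigenvalues of $DX$ at the same zero. These sets are open and their union is $\cH\cap\X^\infty(M)$. Put
\begin{equation}\label{e.const}
d_\kappa:=d\binom{d+\kappa}{d},\qquad k:=5n+2d_\kappa+1,\qquad K:=k+2d^2 .
\end{equation}

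\begin{definition}
Let $\cU\subset\cH_\kappa$ and $B\subset M$ be non-empty open sets. The pair $(\cU,B)$ has a \emph{persistent symmetry} if every $X\in\cU$ admits some $Y\in\cent^K(X)$ such that $X\wedge Y$ does not vanish on $B$.
\end{definition}

This property is preserved when $B$ is made smaller. The next theorem is proved in Section \ref{s.smooth}.

\begin{theorem}\label{t.persistent}
If $(\cU,B)$ has a persistent symmetry, then $X\wedge Y=0$ on $B$ for all $X\in\cU$ and all $Y\in\cent^\infty(X)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t.B} for $r=\infty$]
For integers $\kappa,N$ and a ball $B$ from a countable basis, let $\mathcal N(\kappa,N,B)$ be the set of $X\in\cH_\kappa$ that admit $Y\in\cent^\infty(X)$ with
\[
\|Y\|_{C^{K+1}}\le N,\qquad |X\wedge Y|\ge1/N\ \text{ on }B .
\]
These sets cover all the smooth $X\in\cH$ whose $C^\infty$-centralizer is not collinear. Suppose that one of them is dense in a non-empty open set $\cU\subset\cH_\kappa$. By the Arzel\`a--Ascoli theorem, $(\cU,B)$ has a persistent symmetry. Any element of $\cU\cap\mathcal N(\kappa,N,B)$ then contradicts Theorem \ref{t.persistent}. So all these sets are nowhere dense.
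\end{proof}

\begin{proof}[Proof of Theorem \ref{t.A}]
Intersect the residual sets of Theorems \ref{t.B} and \ref{t.C}.
\end{proof}

\section{Proof that smooth symmetries do not persist}\label{s.smooth}

Throughout this section, $(\cU,B)$ has a persistent symmetry.

\medskip
\noindent\textbf{Idea of the proof.} On a wandering box, the past and the future each impose a differential equation on a symmetry. A count of jets shows that the two can be made incompatible. (Decoupling past and future is a familiar strategy for centralizers, see \cite{Kopell,Sad,PY}.) So no field in $\cU$ has a wandering point in $B$. This forces the symmetries of its orbit foliation to form a finite-dimensional space.

We then use time changes, which do not move the orbits and act linearly on the problem. Since they all keep a symmetry, a large class of functions must be coboundaries. This implies that orbits return to $B$ at a polynomial rate.

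Finally, if $Y$ is a smooth symmetry of $X$, we apply all this to the fields $X+\rho Y$. Their orbits are the straight lines of slope $\rho$ in an orbit of the $\R^2$-action. Averaging over $\rho$, as in Kaufman's proof of the projection theorem \cite{Kaufman}, shows that the coboundary property leaves too few returns.

\subsection{Absence of wandering points}

\begin{proposition}\label{p.wander}
No $X\in\cU$ has a wandering point in $B$.
\end{proposition}

\begin{proof}
Otherwise there is a wandering box $F=(0,\tau)\times\Sigma$ with closure in $B$, where we use flow box coordinates $(t,y)$. Let $\mathfrak a$ be the space of $Y\in\X^K(M)$ with $[X,Y]=0$ outside $F$. For $Y\in\mathfrak a$, let $Y^-(y)$ and $Y^+(y)$ be the $\Sigma$-components of $Y(0,y)$ and $Y(\tau,y)$. Consider the vector spaces of jets
\[
R_l^\pm(y):=\{j^l_yY^\pm:Y\in\mathfrak a\}.
\]
By lower semicontinuity, $\dim R_2^+$ and $\dim R_2^-$ are constant on some open set. In this set choose a point that satisfies Lemma \ref{l.contract} for both $X$ and $-X$, and make it the origin of $\Sigma\subset\R^n$. Let $b:=\binom{n-1+k}{n-1}$ be the number of monomials of degree at most $k$ in $n-1$ variables.

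\begin{claim}\label{c.jets}
We have $\dim R_k^\pm(0)\le d_\kappa+2nb$.
\end{claim}

By symmetry, it is enough to treat $R_k^+$.

Suppose that case (i) of Lemma \ref{l.contract} holds, with sink $\sigma$. Since $X\in\cH_\kappa$, there are $0<\mu_2<\kappa\mu_1$ such that, for $x$ in the basin,
\[
\operatorname{dist}(X_t(x),\sigma)=O(e^{-\mu_1t}),\qquad \|DX_t(x)^{-1}\|=O(e^{\mu_2t}).
\]
For $x=(\tau,y)$ and $t\ge0$ we have $Y(x)=DX_t(x)^{-1}Y(X_t(x))$. So if the $\kappa$-jet of $Y$ at $\sigma$ vanishes, then $Y^+=0$ near $0$. Hence $\dim R^+_k(0)\le d_\kappa$.

Suppose that case (ii) holds. Let $A_i:=Dh_i(0)$, and let $v_i$ be a unit vector minimizing $m_i:=|A_iv_i|$. Then $m_i\to0$, and we may assume $v_i\to v$. For $Y\in\mathfrak a$, let $Y^\infty$ be the projection of $Y$ to $T\Sigma_\infty$ along $X$. By \eqref{e.lie}, $(h_i)_*Y^+=Y^\infty$ near $h_i(0)$ for large $i$. If $j^1_0Y^+=0$, the second derivative transforms as a tensor:
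\[
A_i\,D^2Y^+(0)(v_i,v_i)=D^2Y^\infty(h_i(0))(A_iv_i,A_iv_i).
\]
Thus $m_i|D^2Y^+(0)(v_i,v_i)|\le Cm_i^2$, and in the limit
\begin{equation}\label{e.symbol}
j_0^1Y^+=0\quad\Longrightarrow\quad\partial_v^2Y^+(0)=0\qquad(Y\in\mathfrak a).
\end{equation}

Near $0$, the spaces $R_2^+(y)$ are spanned by the $2$-jets of finitely many fields, so they form a $C^{K-2}$ subbundle. Let $\Pi(y)$ be the projection onto its orthogonal complement. Then $\Pi(y)j^2_yY^+\equiv0$ for all $Y\in\mathfrak a$. Assume that $j_0^{l-1}Y^+=0$, where $2\le l\le k$. Applying $\partial^\alpha$ with $|\alpha|=l-2$ to this identity gives $j^2_0(\partial^\alpha Y^+)\in R_2^+(0)$. This jet has no terms of degree at most one, so \eqref{e.symbol} yields $\partial_v^2\partial^\alpha Y^+(0)=0$.

In linear coordinates whose first basis vector is $v$, the lowest non-zero term of an element of $R_k^+(0)$ therefore has degree at most one in the first variable. So an element of $R_k^+(0)$ is determined by its coefficients on the monomials of degree at most one in that variable. There are at most $2nb$ such coefficients, and Claim \ref{c.jets} follows.

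\smallskip
We now perturb $X$. Let $\mathcal P$ be the space of polynomial maps $w\colon\R^n\to\R^n$ of degree at most $k$ with $w(0)=0$. Fix $\chi\in C_c^\infty(\Sigma)$ equal to $1$ near $0$, and a smooth $\beta$ equal to $0$ near $t=0$ and to $1$ near $t=\tau$. For small $w$, let $X^w$ be the image of $\partial_t$ under
\[
(t,y)\mapsto(t,\,y+\beta(t)\chi(y)w(y))
\]
in $F$, and let $X^w=X$ elsewhere. Then $X^w\in\cU$, so it has a symmetry $Y\in\cent^K(X^w)$ that is not collinear to it at any point of $B$. We have $Y\in\mathfrak a$ and $Y^-(0)\ne0$. Near $0$, the transition map across $F$ is $h=\mathrm{id}+w$, and $Dh\cdot Y^-=Y^+\circ h$. If the $i$-th component of $Y^-(0)$ is non-zero, this reads
\[
\partial_ih=\frac1{Y_i^-}\Big(Y^+\circ h-\sum_{l\ne i}Y_l^-\,\partial_lh\Big).
\]
Argue by induction on the degree in $y_i$. The coefficients of $w$ are then fixed rational functions of $j_0^kY^+$, $j_0^kY^-$ and the restriction of $w$ to $\{y_i=0\}$. Their denominators are powers of $Y_i^-(0)$.

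Hence a neighborhood of $0$ in $\mathcal P$ is covered by the images of $n$ smooth maps, each defined on a manifold of dimension at most $2d_\kappa+5nb$. But \eqref{e.const} gives
\[
\dim\mathcal P=(n+k)b-n>2d_\kappa+5nb .
\]
So these images have measure zero, a contradiction.
\end{proof}

\begin{lemma}\label{l.finite}
For each $X\in\cU$ there is a ball $B'\subset B$ with the following property. Let $S:=\bigcup_{t\in\R}X_t(B')$ and
\[
\nn:=\{Z\in\X^1(M):[X,Z]\wedge X=0\text{ on }S\},\qquad
\nn_0:=\{Z\in\X^1(M):Z\wedge X=0\text{ on }S\}.
\]
Then $\dim\nn/\nn_0\le n$.
\end{lemma}

\begin{proof}
Among all balls $B'\subset B$ and all families $Z_1,\dots,Z_q$ in the corresponding space $\nn$ such that $X,Z_1,\dots,Z_q$ are independent at each point of $B'$, choose one with $q$ maximal. Clearly $q\le n$. By maximality, each $Z\in\nn$ lies in the span of these fields at every point of $B'$. By \eqref{e.lie}, we get $Z=\sum f_iZ_i$ modulo $X$ on $S$, where $f_i\in C^1(S)$ and $Xf_i=0$.

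Suppose that $df_i(x)\ne0$ for some $x\in B'$. Take a small smooth field $E$, compactly supported in $B'$, with $Ef_i\ge0$ and $Ef_i(x)>0$. The set $S$ is invariant under $X+E\in\cU$. The function $f_i$ is non-decreasing along the orbits of $X+E$ in $S$, and strictly increasing near $x$. So $x$ is wandering for $X+E$, contrary to Proposition \ref{p.wander}. Hence the $f_i$ are constant on $B'$, and therefore on $S$.
\end{proof}

\subsection{Time changes and a cohomological equation}

Below, $P(W)$ denotes the differential operator obtained by substituting the derivation $W$ into a polynomial $P$. We write $\ad_W:=[W,\cdot\,]$.

\begin{proposition}\label{p.cohom}
Let $X\in\cU$, and let $B'$ and $S$ be given by Lemma \ref{l.finite}. There exist
\begin{itemize}
\item a smooth function $a>0$, defining a time change $\hat X:=X/a$,
\item a field $W\in\cent^K(\hat X)$ such that $X\wedge W$ does not vanish on $B$,
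\item a monic real polynomial $P$ of degree $j\le n^2+1$ with $P(0)=0$,
\end{itemize}
and constants $m,C$ with the following property. For every $\psi\in C^\infty(M)$ there is a $C^{j+2}$ vector field $V$ on $M$, vanishing on $\zero(X)$, such that $\|V\|_{C^{j+2}}\le C\|\psi\|_{C^m}$ and
\begin{equation}\label{e.cohom}
V=u\hat X,\qquad \hat Xu=P(W)\psi\qquad\text{on }S
\end{equation}
for some function $u$ on $S$.
\end{proposition}

\begin{proof}
Let $\nn^K$ be the space of $C^K$ elements of $\nn$ that vanish on $\zero(X)$, and let $\nn_0^K:=\nn^K\cap\nn_0$. For $Z\in\nn^K$ write $[X,Z]=b_ZX$ on $S$. For $a\in C^\infty(M)$ put
\[
\Lambda(Z,a):=a\,b_Z+Za\in C^0(S).
\]
This expression is bilinear, and for $a>0$ we have
\begin{equation}\label{e.time}
[X/a,Z]=\frac{\Lambda(Z,a)}{a}\cdot\frac Xa\quad\text{on }S .
\end{equation}
Let $\mathcal C:=\{b_V:V\in\nn^K_0\}$. If $V=uX$ on $S$, then $\Lambda(V,a)=X(au)=b_{aV}$. So $\Lambda(\nn_0^K,a)\subset\mathcal C$, with equality when $a>0$. Thus $\Lambda$ induces linear maps
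\[
\Lambda_a\colon\nn^K/\nn_0^K\to C^0(S)/\mathcal C,
\]
which depend linearly on $a$. Their common domain has dimension at most $n$.

Among the functions $a>0$ with $X/a\in\cU$, choose one for which $\Lambda_a$ has maximal rank. Let $W$ be a symmetry of $\hat X=X/a$ given by persistence. Then $W\in\nn^K$ and $\Lambda(W,a)=0$.

For every $a'\in C^\infty(M)$, the class $\Lambda_{a'}W$ lies in the image of $\Lambda_a$. Indeed, let $\Lambda_aZ_1,\dots,\Lambda_aZ_q$ be a basis of this image. If $\Lambda_{a'}W$ were outside it, then the vectors $\Lambda_{a+\eps a'}Z_l$ and $\Lambda_{a+\eps a'}W=\eps\Lambda_{a'}W$ would be independent for small $\eps\neq0$. This contradicts maximality.

Take $a'=a\psi$, so that $\Lambda(W,a')=a\,W\psi$. We obtain $Z\in\nn^K$ with $\Lambda(Z,a)=a\,W\psi$. By \eqref{e.time}, this means $[\hat X,Z]=(W\psi)\hat X$ on $S$. Since $W$ commutes with $\hat X$, the Jacobi identity gives
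\begin{equation}\label{e.ad}
[\hat X,\ad_W^iZ]=(W^{i+1}\psi)\hat X\quad\text{on }S,\qquad 0\le i\le n^2 .
\end{equation}

In the same way, $\ad_W$ maps the $C^2$ elements of $\nn$ into $\nn$, and those of $\nn_0$ into $\nn_0$. So the powers $\ad_W^i$, for $0\le i\le n^2$, induce $n^2+1$ linear maps $\nn^K/\nn^K_0\to\nn/\nn_0$. They belong to a space of dimension at most $n^2$. Hence there is a monic polynomial $p$ of degree at most $n^2$ with $p(\ad_W)\nn^K\subset\nn_0$.

Put $P(z):=zp(z)$ and $V:=p(\ad_W)Z$. The field $V$ vanishes on $\zero(X)$ and has the form $u\hat X$ on $S$. By \eqref{e.ad}, it satisfies \eqref{e.cohom}. It is of class $C^{K-n^2}$, and $K-n^2\ge j+3$.

It remains to prove the estimate. Let $E_N$ be the set of $\psi$ for which such a $V$ exists with $\|V\|_{C^{j+3}}\le N$. These sets are convex and symmetric, and they cover the Fr\'echet space $C^\infty(M)$. By Baire's theorem, some $\overline{E_N}$ contains a set $\{\|\psi\|_{C^m}\le\eps\}$. By the Arzel\`a--Ascoli theorem, each $\psi\in\overline{E_N}$ admits a solution with $\|V\|_{C^{j+2}}\le N$. We conclude by homogeneity.
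\end{proof}

By \eqref{e.dom}, the function $u$ is bounded by $C\|\psi\|_{C^m}$. Integrating \eqref{e.cohom}, we get
\begin{equation}\label{e.bounded}
\Big|\int_{t_1}^{t_2}(P(W)\psi)(\hat X_t(x))\,dt\Big|\le C\|\psi\|_{C^m}
\end{equation}
for all $x\in S$, $t_1<t_2$ and $\psi\in C^\infty(M)$.

\subsection{Polynomial recurrence}

We keep the notation of Proposition \ref{p.cohom}.

\begin{proposition}\label{p.recur}
For every $x\in B'$ and every neighborhood $U$ of $x$, there are $c,\alpha>0$ such that
\[
\mathrm{Leb}\{t\in[-T,T]:X_t(x)\in U\}\ge c\,T^\alpha\qquad\text{for all }T\ge1 .
\]
\end{proposition}

\begin{proof}
It suffices to prove this for $\hat X$, which we now denote by $X$. Given $\psi$, let $V$ and $u$ be as in \eqref{e.cohom}, and put $v:=P(W)u$. As $X$ and $W$ commute,
\begin{equation}\label{e.v}
Xv=P(W)^2\psi\quad\text{on }S .
\end{equation}

\begin{claim}\label{c.small}
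There are $C,\gamma>0$, independent of $\psi$, with the following property. If $v$ is constant on a segment of the orbit of $x$ of duration $\ell\ge1$, then $|v|\le C\ell^{-\gamma}\|\psi\|_{C^m}$ on this segment.
\end{claim}

Normalize $\|\psi\|_{C^m}=1$. On $S$ we have $(W^iu)X=\ad_W^iV$. So \eqref{e.dom} gives $|W^iu|\le C$ for $0\le i\le j+1$. In particular $v$ is bounded, and we may assume that $\ell$ is large. Put $A:=(j+3)(m+1)$ and $\eps:=\ell^{-1/(A+1)}$. There are two cases.

\emph{The segment stays at distance at least $\eps$ from $\zero(X)$.} Extend $u$ to $M_X$ by the formula $\langle V,X\rangle/|X|^2$, and cut it off within distance $\eps/2$ of $\zero(X)$. The resulting function has $C^{j+1}$ norm at most $C\eps^{-j-2}$. Mollify it at scale $\eps^{j+3}$. We obtain $\phi\in C^\infty(M)$ with $\|\phi\|_{C^m}\le C\eps^{-A}$, and with $|P(W)\phi-v|\le C\eps$ on the segment. Applying \eqref{e.bounded} to $\phi$ gives
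\[
|v|\le C\eps+C\eps^{-A}/\ell\le C\eps .
\]

\emph{The segment contains a point $y$ within $\eps$ of a zero $\sigma$.} Fix $s_0>0$ with $W_s(x)\in B'$ for $|s|\le s_0$. For these $s$, the point $z=W_s(y)$ belongs to $S$ and lies within $C\eps$ of $\sigma$. In a chart centered at $\sigma$, the equation $V=uX$ gives
\[
\big|\big(DV(\sigma)-u(z)DX(\sigma)\big)z\big|\le C|z|^2 .
\]
Hence the characteristic polynomial of $DX(\sigma)^{-1}DV(\sigma)$ has modulus at most $C\eps$ at $u(z)$. So $u(z)$ lies within $C\eps^{1/d}$ of one of its $d$ roots. By continuity, $g(s):=u(W_s(y))$ has oscillation at most $C\eps^{1/d}$ on $[-s_0,s_0]$. Since $\|g\|_{C^{j+1}}\le C$, interpolation gives $|g^{(i)}(0)|\le C\eps^{1/(d(j+1))}$ for $1\le i\le j$. As $P(0)=0$, the same bound holds for $v(y)$. This proves Claim \ref{c.small}.

\smallskip
Take a flow box $F=(-\tau,\tau)\times\Sigma\subset U\cap B'$ centered at $x$, with $\tau\le1/2$. In this box $W=\overline W(y)+\omega(y)\partial_t$, where $\overline W$ is a non-vanishing field on $\Sigma$. Choose a linear coordinate $y_1$ with $\overline Wy_1(0)\ne0$. A suitable multiple $\psi_0$ of $y_1^{2j}$ satisfies $P(\overline W)^2\psi_0\ge1$ on a ball $\{|y|\le2\delta\}\subset\Sigma$.

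Let $T\ge2$, and let $N\ge1$ be the number of times $t\in[-T,T]$ at which $X_t(x)\in\{0\}\times\Sigma$. The orbit spends time at least $2\tau N$ in $U$ during $[-T-1,T+1]$. So it suffices to bound $N$ from below by a power of $T$, and we may assume $N\le T/4$. Then each of $[-T+\tau,0]$ and $[0,T-\tau]$ contains an interval of length $T/(4N)$ during which the orbit is outside $F$. Pick $t_-<0<t_+$ in these two intervals.

Divide $\{\delta<|y|<2\delta\}$ into $N+1$ open annuli of equal width. One of them contains none of the $N$ intersection points. Let $\chi$ be a cutoff which passes from $1$ to $0$ strictly inside this annulus, with $\|\chi\|_{C^m}\le CN^m$. Take $\beta\in C_c^\infty(-\tau,\tau)$ of integral one, and put $\psi(t,y):=\beta(t)\chi(y)\psi_0(y)$.

The integral of $P(W)^2\psi$ along the crossing of $F$ through $(0,y)$ equals $P(\overline W)^2(\chi\psi_0)(y)$. This number is non-negative at each of the $N$ intersection points, and it is at least $1$ at $x$. By \eqref{e.v}, $v$ is constant on the two intervals chosen above. Claim \ref{c.small} now gives
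\[
1\le v(X_{t_+}(x))-v(X_{t_-}(x))\le CN^m(T/N)^{-\gamma}.
\]
Hence $N\ge c\,T^{\gamma/(m+\gamma)}$.
\end{proof}

\subsection{Proof of Theorem \ref{t.persistent}}

Suppose that $X\in\cU$ and $Y\in\cent^\infty(X)$ are independent at some point of $B$. After shrinking $B$, we have smooth coordinates on it in which $X=\partial_1$ and $Y=\partial_2$. For small $\rho$, the field $X^\rho:=X+\rho Y$ belongs to $\cU$. This is where the smoothness of $Y$ is essential.

\subsubsection*{Uniform constants}

Apply Propositions \ref{p.cohom} and \ref{p.recur} to each $X^\rho$. We obtain $B'_\rho$, $a_\rho$, $W_\rho$ and $P_\rho$, and we put $L_\rho:=a_\rho P_\rho(W_\rho)$. Since $W_\rho$ is not collinear to $X^\rho$, there are rational numbers $c_3,\dots,c_d$ and a rational cube $D$, with $\overline D\subset B'_\rho$, such that the function
\[
\theta_\rho:=x_2-\rho x_1+c_3x_3+\dots+c_dx_d
\]
satisfies $W_\rho\theta_\rho\ne0$ on $\overline D$. Let $p$ be the center of $D$, and let $D_0$ be the concentric cube of half the size. For a large enough integer $m$, the following properties hold.
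\begin{enumerate}
\item[(a)] For all $\psi\in C_c^\infty(D)$, the integral of $L_\rho\psi$ along any orbit segment of $X^\rho$ has modulus at most $m\|\psi\|_{C^m}$.
\item[(b)] The $C^K$ norms of $W_\rho$, $a_\rho$, $1/a_\rho$ and the coefficients of $P_\rho$ are bounded by $m$, and $|W_\rho\theta_\rho|\ge2/m$ on $D$.
\item[(c)] For all $T\ge1$, the $X^\rho$-orbit of $p$ spends time at least $T^{1/m}/m$ in $D_0$ during $[-T,T]$.
\end{enumerate}
Here (a) comes from \eqref{e.bounded}. Orbits outside the saturation of $B'_\rho$ do not meet $D$.

There are countably many possibilities for $(c_3,\dots,c_d,D,m)$ and $j=\deg P_\rho$. By Baire's theorem, these data are the same for a dense subset $I'$ of some interval $I$. Let $\rho_*$ be the center of $I$, and put $\theta:=\theta_{\rho_*}$. Shrinking $I$ around $\rho_*$, we get $|W_\rho\theta|\ge1/m$ on $D$ for $\rho\in I'$. Replace $X$ by $X^{\rho_*}$ and translate the parameter. Now
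\[
I=(-\eta,\eta)\ \text{ with }\eta\le1,\qquad X\theta=0,\qquad Y\theta=1 .
\]

\subsubsection*{Counting returns in the plane}

Let $\Phi(t,s):=X_t(Y_s(p))$. The line $t\mapsto\Phi(t,\sigma+\rho t)$ is an orbit of $X^\rho$. For an open set $U$, put
\[
\mathsf A(U,T):=\mathrm{Leb}\{(t,s)\in[-T,T]^2:\Phi(t,s)\in U\}.
\]

\begin{lemma}\label{l.fourier}
If $U\Subset U'\Subset D$, there is $C$ such that for all $T,\lambda\ge1$,
\[
\mathsf A(U,T)\le C\lambda^{2m+1}T+C\lambda^{-2}\mathsf A(U',2T).
\]
\end{lemma}

\begin{proof}
The constants below do not depend on $T$, $\lambda$ or $\rho$. Take $\phi,\chi\in C_c^\infty(U')$ with values in $[0,1]$, such that $\phi=1$ on $U$ and $\chi=1$ on $\supp\phi$. Take $\omega\in C_c^\infty((-2,2)^2)$ with values in $[0,1]$ and equal to $1$ on $[-1,1]^2$. For $f\in C_c(D)$, put
\[
\cE f(t,s):=\omega(t/T,s/T)\,f(\Phi(t,s)).
\]
For $G\in C_c(\R^2)$, with unitary Fourier transform $\widehat G$, put
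\[
|G|_\rho^2:=\int_{\lambda/2}^{2\lambda}|\widehat G(-\rho\xi,\xi)|^2\,\xi\,d\xi,\qquad
\|G\|_\Gamma^2:=\int_I|G|_\rho^2\,d\rho .
\]
The second quantity is the integral of $|\widehat G|^2$ over a sector $\Gamma$, which contains the disk of center $(0,\lambda)$ and radius $\eta\lambda/2$. In particular $\|G\|_\Gamma\le\|G\|_{L^2}$. Up to a constant, $\xi\mapsto\widehat G(-\rho\xi,\xi)$ is the Fourier transform of the integrals of $G$ along lines of slope $\rho$. So Plancherel's theorem gives
\begin{equation}\label{e.slice}
|G|_\rho^2\le C\lambda\int_\R\Big|\int_\R G(t,\sigma+\rho t)\,dt\Big|^2d\sigma .
\end{equation}

Let $G_0:=\cE(e^{\ii\lambda\theta}\phi)$. The function $\theta\circ\Phi-s$ is locally constant on $\Phi^{-1}(D)$. Hence the gradient of $e^{-\ii\lambda s}G_0$ is bounded by $C$, and it vanishes outside a set of area $\mathsf A(U',2T)$. By Plancherel's theorem,
\begin{equation}\label{e.lower}
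\mathsf A(U,T)\le\|G_0\|_{L^2}^2\le\|G_0\|_\Gamma^2+C\lambda^{-2}\mathsf A(U',2T).
\end{equation}

To estimate $\|G_0\|_\Gamma$, fix $\rho\in I'$. By (b), the function $g_\rho:=a_\rho^{-1}(W_\rho\theta)^{-j}$ is bounded in $C^K(D)$. Let $g$ be its mollification near $\supp\phi$ at a scale comparable to $1/\lambda$, and put $\psi:=(\ii\lambda)^{-j}e^{\ii\lambda\theta}\phi g$. Then $\|\psi\|_{C^m}\le C\lambda^m$. Since $K\ge d+j+2$, the Leibniz rule gives
\[
L_\rho\psi=e^{\ii\lambda\theta}(\phi+R),\qquad\supp R\subset\supp\phi,\qquad\|R\|_{C^{d+1}}\le C/\lambda .
\]

The cutoff $\omega(t/T,s/T)$ has uniformly bounded variation along lines. By (a) and an integration by parts, the integral of $\cE(L_\rho\psi)$ along the line $s=\sigma+\rho t$ is at most $C\lambda^m$ in modulus. It vanishes for $|\sigma|>4T$. So \eqref{e.slice} gives $|\cE(L_\rho\psi)|_\rho^2\le C\lambda^{2m+1}T$.

The remainder $R$ depends on $\rho$, and we remove this dependence by a Fourier expansion. Let $(e_\nu)_{\nu\in\Z^d}$ be the exponentials of modulus one associated with the cube $D$. Then $R=\sum_\nu r_\nu\chi e_\nu$, with $|r_\nu|\le C\lambda^{-1}(1+|\nu|)^{-d-1}$. Therefore
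\[
|G_0|_\rho\le C\lambda^{m+1/2}T^{1/2}+\frac C\lambda\sum_\nu(1+|\nu|)^{-d-1}\big|\cE(e^{\ii\lambda\theta}\chi e_\nu)\big|_\rho .
\]
Both sides are continuous in $\rho$, so this inequality holds on all of $I$. Take the norm in $L^2(I)$, and use
\[
\|\cE(e^{\ii\lambda\theta}\chi e_\nu)\|_\Gamma^2\le\|\cE(e^{\ii\lambda\theta}\chi e_\nu)\|_{L^2}^2\le\mathsf A(U',2T).
\]
We obtain $\|G_0\|^2_\Gamma\le C\lambda^{2m+1}T+C\lambda^{-2}\mathsf A(U',2T)$. Together with \eqref{e.lower}, this proves the lemma.
\end{proof}

\subsubsection*{Conclusion}

Fix an open set $U$ with $D_0\Subset U\Subset D$, and let $q:=m(2m+1)$. Apply Lemma \ref{l.fourier} along a chain $U\Subset U_1\Subset\dots\Subset U_q\Subset D$, and bound the last area trivially. This gives
\[
\mathsf A(U,T)\le C\lambda^{2m+1}T+C\lambda^{-2q}T^2 .
\]
With $\lambda=T^{1/(2q)}$, we find
\begin{equation}\label{e.area}
\mathsf A(U,T)\le C\,T^{1+1/(2m)}\qquad\text{for all }T\ge1 .
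\end{equation}

Let $f\colon M\to[0,1]$ be continuous, supported in $U$ and equal to $1$ on $D_0$. By (c), we have $\int_{-T}^Tf(\Phi(t,\rho t))\,dt\ge T^{1/m}/m$ for $\rho\in I'$. By continuity, this holds for all $\rho\in I$. Integrate over $I$, substitute $s=\rho t$ for $|t|\ge1$, and split the range of $|t|$ dyadically. Using \eqref{e.area},
\[
\frac{2\eta}{m}\,T^{1/m}\le4\eta+\sum_{1\le2^i\le T}2^{-i}\mathsf A(U,2^{i+1})\le C\,T^{1/(2m)} .
\]
This fails for large $T$. The contradiction proves Theorem \ref{t.persistent}, and with it Theorems \ref{t.B} and \ref{t.A}. \qed

\end{document}
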